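\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{dfn}[thm]{Definition}
\newenvironment{statement}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\Cb}{\overline{\mathcal C}}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\htop}{h_{\mathrm{top}}}

\begin{document}

\title{Core and pseudo-Anosov representatives for hyperbolic automorphisms.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every atoroidal automorphism of a free group is induced by a canonical pseudo-Anosov homeomorphism of a compact aspherical ANR of dimension $2$. The same holds for any automorphism of a torsion-free hyperbolic group with hyperbolic mapping torus. The universal cover is the core of a product of two trees, and it is also a quotient of the space of triples of boundary points. The recurrent dynamics of this homeomorphism is present in every homeomorphism inducing the same automorphism. For free groups, we show that it has Markov partitions, we compute its entropy, and we prove that its suspension flow is the same for all the fibrations in a fibered cone. In the fully irreducible case the space is locally CAT(0), and we compute its Hausdorff dimension.
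\end{abstract}

Take a mapping class of a closed hyperbolic surface which has no periodic curve. By the work of Thurston, its mapping torus is hyperbolic, and it contains a pseudo-Anosov homeomorphism \cite{Th}. This homeomorphism is a normal form. It is unique up to conjugacy, its dynamics is present in every homeomorphism of its class \cite{Ha}, and its suspension flow is shared by all the fibrations in a fibered cone \cite{Fr1}.

Now take an automorphism $\Phi$ of a finitely generated free group which is \emph{atoroidal}, i.e.\ has no non-trivial periodic conjugacy class. Its mapping torus is again hyperbolic \cite{BF,Br}. But the usual substitute for the normal form is a relative train track map \cite{BH}. Such a map is not invertible, depends on choices, and measures the growth of $\Phi$ but not that of $\Phi^{-1}$.

In \cite{Gui}, Guirardel constructed a \emph{core} in the product of two trees. For the trees dual to the foliations of a pseudo-Anosov homeomorphism, it gives back the universal cover of the surface. For the stable and unstable trees of an automorphism of a free group, he proved that the quotient of the core is a pinched surface if both trees are geometric. He deduced that this hypothesis never holds for a fully irreducible atoroidal automorphism.

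In this article we show that a core provides the missing normal form, with no assumption of geometricity or irreducibility. The space we get is a compact absolute neighbourhood retract (ANR). For a free group it cannot be a finite complex (Example 2 in section \ref{sec_examples}).

Let $f$ be a homeomorphism of a compact connected ANR $X$, and lift it to the universal cover $\tilde X$. Two points of $\tilde X$ are in the same \emph{stable leaf} (resp.\ \emph{unstable leaf}) if their forward (resp.\ backward) orbits stay at bounded distance, as measured by a word metric on $\pi_1(X)$. We say that $f$ is \emph{pseudo-Anosov} if all leaves are connected, and a stable leaf meets an unstable leaf in at most one point. Such a homeomorphism is expansive, because two orbits which stay very close in $X$ lift to orbits which stay close in $\tilde X$.

\begin{statement}{Main Theorem}
Let $F$ be a non-trivial torsion-free hyperbolic group, and let $\Phi$ be an automorphism of $F$ such that $F\rtimes_\Phi\Z$ is hyperbolic.

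Then $\Phi$ is induced by a pseudo-Anosov homeomorphism $f$ of a compact aspherical ANR $X$ of dimension $2$, which is the smallest one: for any pseudo-Anosov homeomorphism $f':X'\to X'$ inducing $\Phi$, there is an embedding $j:X\to X'$ inducing the identity of $F$, with $j\circ f=f'\circ j$. This determines $(X,f)$ up to conjugacy.
\end{statement}

The space has a short description. Start with the space of triples of distinct points of $\partial F$, and identify two triples when the centers of their images under $\Phi^n$ stay at bounded distance for $n\in\Z$. The quotient is $\tilde X$. This description gives the compactness of $X$, and the description as a core gives its topology.

The other properties of the normal form on a surface have counterparts too. Let $\Omega\subset X$ be the closure of the set of points which are recurrent for both $f$ and $f^{-1}$. It contains all periodic orbits and carries all invariant probability measures.

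\begin{statement}{Theorem \ref{thm_shadow}}
Any homeomorphism $f'$ of a compact connected ANR which induces $\Phi$ has a compact invariant set semi-conjugate onto $(\Omega,f)$. In particular $\htop(f')\geq\htop(f)$.
\end{statement}

For the remaining results, $F$ is free. We denote by $\lambda$ and $\mu$ the exponential growth rates of $\Phi$ and $\Phi^{-1}$. They are different in general.

\begin{statement}{Theorem \ref{thm_entropy}}
The homeomorphism $f$ is a factor of a subshift of finite type, so it has Markov partitions. Its entropy is $\max(\log\lambda,\log\mu)$.
\end{statement}

A \emph{fibration} of $G=F\rtimes_\Phi\Z$ is an epimorphism $G\to\Z$ with finitely generated kernel. Each fibration has its own monodromy, hence its own pseudo-Anosov homeomorphism.

\begin{statement}{Theorem \ref{thm_cone}}
The fibrations of a hyperbolic free-by-cyclic group $G$ are the primitive integral points of a disjoint union of open rational polyhedral cones in $H^1(G;\R)$. All the fibrations in one cone have the same space $\tilde X$, with the same action of $G$, and their suspension flows are orbit equivalent.
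\end{statement}

Finally, we come back to the setting of \cite[Section 9]{Gui}.

\begin{statement}{Theorem \ref{thm_iwip}}
If $\Phi$ is atoroidal and fully irreducible, then $\tilde X$ is Guirardel's core of the completed stable and unstable trees. Thus this core is cocompact, and $X$ is locally CAT(0). Its Hausdorff dimension is
$$1+\max\Big(\frac{\log\lambda}{\log\mu},\frac{\log\mu}{\log\lambda}\Big).$$
\end{statement}

We do not get a canonical form for automorphisms having periodic conjugacy classes. For an arbitrary exponentially growing automorphism of a free group, we only get a representative on an orbispace, after a choice of Dehn filling (Example 3).

\medskip
Our construction is related to several earlier ones.
\begin{description}
\item[\normalfont\textsl{Hearts and limit sets.}] Coulbois, Hilion and Lustig found a compact heart in one completed tree \cite{CHL}. Coulbois proved that the limit set of the repelling tree of a fully irreducible automorphism has dimension $\log\lambda/\log\mu$ \cite{Cou}. He reports a suggestion of Mosher that this ratio should govern the dimension of the core in the parageometric case \cite{HM}. Theorem \ref{thm_iwip} gives the formula.
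\item[\normalfont\textsl{Growth of intersection numbers.}] For fully irreducible automorphisms, Behrstock, Bestvina and Clay computed the growth of the cores of pairs of simplicial trees \cite{BBC}. Our entropy estimate (Lemma \ref{lem_count}) is a version of their upper bound which needs no train tracks.
\item[\normalfont\textsl{Semi-flows.}] Dowdall, Kapovich and Leininger \cite{DKL1,DKL2}, and Algom-Kfir, Hironaka and Rafi \cite{AHR}, developed Fried's theory for the semi-flow of a train track map. Theorem \ref{thm_cone} gives a flow, which is canonical and does not require irreducibility.
\item[\normalfont\textsl{Flows from pairs of trees.}] In hyperbolic $3$-manifolds, Calegari and Loukidou construct pseudo-Anosov flows whose orbit space lies in a product of two trees \cite{CL}. Their setting provides an invariant circle, which we do not have.
\end{description}

The paper is organized in six sections. Section \ref{sec_prelim} introduces the two trees, which are dendrites due to Bowditch. In section \ref{sec_def} we define the core and compare it with the space of triples. The Main Theorem and Theorem \ref{thm_shadow} are proved in section \ref{sec_char}. Sections \ref{sec_entropy}, \ref{sec_cone} and \ref{sec_iwip} contain the three results on free groups.

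The starting point of this work is Criterion 3.2 of \cite{Gui}, which produces a point of the core from three ends. We show that in our setting every point arises in this way. The action of automorphisms on the space of triples comes from \cite{Gr}, and the idea of mapping a homeomorphism to a product of two trees comes from \cite{Ha,Fa}.

\tableofcontents

\section{Definitions and preliminaries}\label{sec_prelim}

\subsection{Basic vocabulary}

We use the terminology of \cite{Gui}, with the numbering of its arXiv version. A \emph{direction} at a point $x$ of an $\R$-tree $T$ is a component of $T\setminus\{x\}$, and $x$ is a \emph{cut point} if there are at least two of them. A \emph{quadrant} of $T_1\times T_2$ is a product of two directions. We only use directions based at cut points; this is harmless, since any direction is a union of those. Two quadrants $\delta_1\times\delta_2$ and $\delta'_1\times\delta'_2$ \emph{face each other} if $\delta_1\cup\delta_1'=T_1$ and $\delta_2\cup\delta_2'=T_2$.

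A subset of $T_1\times T_2$ has \emph{convex fibers} if it meets each $\{x\}\times T_2$ and each $T_1\times\{y\}$ in a connected, possibly empty, set. The complement of a union of quadrants has this property.

\begin{fact}[{\cite[Prop.~4.6, Lemmas 4.18 and 5.4]{Gui}}]\label{fact_gui}
Let $T_1,T_2$ be $\R$-trees.
\begin{enumerate}
\item Consider a family of quadrants, no two of which face each other. If the complement of their union projects onto $T_1$ and onto $T_2$, then it is a retract of $T_1\times T_2$.
\item If $E\subset T_1\times T_2$ is non-empty, connected, and has convex fibers, then the complement of $\overline E$ is a union of quadrants.
\end{enumerate}
\end{fact}

We denote by $m(a,b,c)$ the median of three points in a tree. In a product of two trees it is taken in each coordinate. It depends continuously on $(a,b,c)$. A \emph{dendrite} is a locally connected metrizable continuum containing no circle. It can be metrized as a compact $\R$-tree \cite{Bing}, so all of the above applies to dendrites.

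\subsection{The two dendrites}

In the whole paper, $F$ is an infinite hyperbolic group, and $\Phi$ is an automorphism such that
$$G=\langle F,t\mid t^{-1}gt=\Phi(g)\rangle$$
is hyperbolic. This forces $F$ to be non-elementary. We allow torsion, except when we speak of the quotient space $X$.

Fix a finite generating set $S$ of $F$, with word metric $d$, and let $d_n(g,h)=d(\Phi^n g,\Phi^n h)$. Let $Y$ be the Cayley graph of $G$ for $S\cup\{t\}$. Its \emph{level} $Y_n$ is the subgraph spanned by $Ft^n$. Via $g\mapsto gt^n$, the path metric of $Y_n$ is $d_n$. If two points of $Y_n$ are at distance at most $A$ in $Y$, their $d_n$-distance is bounded in terms of $A$ only. Let $Y_+$ and $Y_-$ be the subgraphs spanned by the levels $n\geq0$ and $n\leq 0$, with their own path metrics.

\begin{fact}[Bowditch \cite{Bd}, Field {\cite[Theorems A, B, C]{Fi}}]
The graphs $Y_\pm$ are hyperbolic, and their boundaries $D_\pm=\partial Y_\pm$ are dendrites. The inclusions $F\subset Y_\pm$ extend continuously to surjective maps $Q_\pm:\partial F\to D_\pm$.
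\end{fact}

We write
$$D=D_+\times D_-,\qquad Q=(Q_+,Q_-),\qquad \Lambda=Q(\partial F)\subset D.$$
An element of $G$ shifts all levels by the same amount, so $G$ acts on $D_\pm$ by homeomorphisms. It also acts on $\partial F$, with $t^{-1}$ acting as $\Phi$, and $Q$ is $G$-equivariant.

A \emph{$K$-section} is a sequence $s=(s_n)_{n\in\Z}$ in $F$ with $d_n(s_n,s_{n+1})\leq K$. We identify it with the sequence of points $s_nt^n$ of $Y$. Since the level is a $1$-Lipschitz function, this is a quasi-geodesic of $Y$, and its two halves are quasi-geodesic rays of $Y_\pm$, with constants depending only on $K$. We denote by $e(s)=(e_+(s),e_-(s))\in D$ their endpoints.

\begin{lem}\label{lem_sections}
For each $K$ there is $R$ such that the following holds for $K$-sections $s,s',s^k$.
\begin{enumerate}
\item $e_+(s)=e_+(s')$ if and only if $d_n(s_n,s'_n)$ is bounded for $n\geq0$, and similarly for $e_-$.
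\item If $e(s)=e(s')$, then $d_n(s_n,s'_n)\leq R$ for all $n$. If $s_i=s_i'$ and $s_j=s_j'$, the same bound holds for $i\leq n\leq j$.
\item If $\limsup_k d_n(s^k_n,s_n)$ is bounded independently of $n$, then $e(s^k)\to e(s)$.
\item If $s^k_0\to\xi\in\partial F$, then $e(s^k)\to Q(\xi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Nearby points have nearby levels, so a bound on the Hausdorff distance between two sections gives a bound on $d_n(s_n,s_n')$. The first three assertions then follow from the stability of quasi-geodesics, applied in $Y_\pm$ for 1 and 3, and in $Y$ for 2.

For 4, a half section which meets the ball of radius $r$ about $1$ starts in the ball of radius $(K+2)r$. So the halves of $s^k$ eventually avoid any given ball. Being uniform quasi-geodesics, their endpoints have the same limit as their origins, namely $Q_\pm(\xi)$.
\end{proof}

\subsection{Models}

\begin{dfn}[Model]
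A \emph{model} is a non-empty connected locally compact metrizable space $Z$, with an action of $G$ whose restriction to $F$ is properly discontinuous and cocompact. We denote by $\tilde f$ the action of $t^{-1}$.
\end{dfn}

For instance, if a homeomorphism of a compact connected ANR induces $\Phi$, then the universal cover is a model: take the lift such that $\tilde f(gz)=\Phi(g)\tilde f(z)$.

Fix a compact set $B\subset Z$ with $F.B=Z$. For $z\in Z$, choose $s_n(z)\in F$ such that
$$z\in s_n(z)t^n.B,\qquad\text{that is,}\qquad \tilde f^n(z)\in\Phi^n(s_n(z)).B.$$
By proper discontinuity, $s(z)$ is a $K$-section with $K$ independent of $z$. Other choices, including that of $B$, move $s_n(z)$ by a uniformly bounded $d_n$-distance. So we can define the \emph{shadow map}
$$\sigma=(\sigma_+,\sigma_-):Z\to D,\qquad \sigma(z)=e(s(z)).$$
By Lemma \ref{lem_sections}(1), the stable and unstable leaves of the introduction are the fibers of $\sigma_+$ and $\sigma_-$.

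\begin{dfn}[Pseudo-Anosov model]
A model is \emph{pseudo-Anosov} if $\sigma$ is injective, and $\sigma_+$ and $\sigma_-$ have connected fibers.
\end{dfn}

\begin{lem}\label{lem_shadow}
The shadow map is continuous and $G$-equivariant. If $z_k$ leaves every compact set, then $\sigma(z_k)$ accumulates only on $\Lambda$. Moreover $\overline{\sigma(Z)}=\sigma(Z)\cup\Lambda$.

If $j:Z'\to Z$ is a continuous $G$-map between models, then $\sigma\circ j$ is the shadow map of $Z'$.
\end{lem}

\begin{proof}
An element $g\in G$ sends a section of $z$ to a section of $gz$, which gives equivariance. For fixed $n$, the closed sets $gt^n.B$, $g\in F$, form a locally finite family. So if $z_k\to z$, then $s_n(z_k)$ is a possible choice for $s_n(z)$ when $k$ is large. Continuity follows from Lemma \ref{lem_sections}(3).

If $z_k$ leaves every compact set, then $s_0(z_k)$ accumulates only on $\partial F$, and every point of $\partial F$ is obtained in this way. Lemma \ref{lem_sections}(4) gives the two statements about $\Lambda$. For the last statement, take $B$ containing $j(B')$.
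\end{proof}

\section{The main definition}\label{sec_def}

\subsection{Light quadrants and medians}

\begin{dfn}[Core]
A quadrant of $D$ is \emph{light} if it does not meet $\Lambda$. We denote by $\Cb$ the complement of the union of the light quadrants. The \emph{core} of $\Phi$ is $\C=\Cb\setminus\Lambda$.
\end{dfn}

The set $\Cb$ is compact and $G$-invariant. The core is open in $\Cb$, so it is locally compact. Consider the continuous $G$-equivariant map
$$\pi=(\pi_+,\pi_-):(\partial F)^3\to D,\qquad \pi(\xi_1,\xi_2,\xi_3)=m(Q\xi_1,Q\xi_2,Q\xi_3).$$

\begin{prop}\label{prop_median}
The image of $\pi$ is $\Cb$.
\end{prop}

\begin{proof}
If a direction contains the median of three points, it contains at least two of them. So a quadrant containing the median of three points of $\Lambda$ contains one of them, and is not light. Thus the image of $\pi$ lies in $\Cb$.

Conversely, let $(x,y)\in\Cb$. Since $Q_+$ and $Q_-$ are onto, $\Lambda$ contains points $a=(x,y')$ and $b=(x',y)$. If $y'=y$ or $x'=x$, then $(x,y)\in\Lambda$ is the image of a constant triple. Otherwise, take $p\in\,]x,x'[$ and $q\in\,]y,y'[$. The quadrant based at $(p,q)$ and containing $(x,y)$ is not light, so it contains some $c\in\Lambda$. Then $m(a,b,c)\in[x,p]\times[y,q]$. Letting $p\to x$ and $q\to y$, we see that $(x,y)$ lies in the image of $\pi$, since this image is compact.
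\end{proof}

\subsection{Medians and centers}

Let $\Theta\subset(\partial F)^3$ be the set of triples of distinct points. Recall that $F$ acts properly discontinuously and cocompactly on $\Theta$. For $\theta\in\Theta$, choose a \emph{center} $c(\theta)\in F$, at uniformly bounded distance from the three sides of $\theta$. Then
$$c_n(\theta)=\Phi^{-n}\big(c(\Phi^n\theta)\big)$$
is a center of $\theta$ for the metric $d_n$. Quasi-isometries coarsely preserve centers, so $(c_n(\theta))_{n\in\Z}$ is a $K$-section with $K$ independent of $\theta$. We denote it by $\gamma_\theta$, and we write $\gamma_\theta(n)=c_n(\theta)t^n\in G$.

\begin{lem}\label{lem_center}
For all $\theta\in\Theta$, one has $\pi(\theta)=e(\gamma_\theta)$.
\end{lem}

\begin{proof}
We treat the first coordinate. Given $\xi\neq\eta$ in $\partial F$, choose a geodesic from $\xi$ to $\eta$ in each level $n\geq0$, and let $\mathcal L\subset Y_+$ be the set of their vertices. This is Mitra's ladder \cite{Mi}. Nearest point projections coarsely commute with quasi-isometries, so projecting in each level gives a coarsely Lipschitz retraction $Y_+\to\mathcal L$. Hence $\mathcal L$ is quasiconvex.

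We claim that the limit set of $\mathcal L$ is connected. There is $A\geq1$ such that each vertex of $\mathcal L$ is $A$-close to a vertex of $\mathcal L$ in the next level. Given a ball of $Y_+$, take a level $N$ above it. Any two vertices of $\mathcal L$ of level at least $N$ are joined in $\mathcal L$, outside the ball, by a chain with steps at most $A$. All but finitely many of the other vertices can be joined to level $N$ by such a chain. If the limit set were the union of two disjoint non-empty compact sets, they would have disjoint closed neighbourhoods in $Y_+\cup D_+$. Outside a large ball, these neighbourhoods would cover $\mathcal L$, and no step of size $A$ could go from one to the other. This is a contradiction.

The limit set contains $Q_+\xi$ and $Q_+\eta$, so it contains the arc joining them. Therefore $\pi_+(\theta)$ lies in the limit sets of the ladders of all three sides of $\theta$. By quasiconvexity, a geodesic ray of $Y_+$ converging to $\pi_+(\theta)$ stays at bounded distance from the three ladders. A vertex of level $n$ on this ray is then at bounded $d_n$-distance from the three sides of $\theta$, hence from $c_n(\theta)$. So the ray converges to $e_+(\gamma_\theta)$.
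\end{proof}

By Lemma \ref{lem_sections}(1), two triples of $\Theta$ have the same image under $\pi$ exactly when they are identified in the description of $\tilde X$ given in the introduction.

Let $T_\pm=\pi_\pm(\Theta)\subset D_\pm$. If $x$ is a cut point of $D_\pm$, it is the median of itself and of two points in distinct directions at $x$. So $T_\pm$ contains all cut points, and is a dense subtree of $D_\pm$.

\begin{lem}\label{lem_disjoint}
The set $\Lambda$ does not meet $T_+\times T_-$.
\end{lem}

\begin{proof}
Assume that $Q(\xi)=(x,y)\in T_+\times T_-$. Since $x$ is the image of a triple of distinct points, $x\in[Q_+\eta,Q_+\zeta]$ for some $\eta,\zeta$ different from $\xi$. Take $\xi'\neq\xi$ close to $\xi$. Then $x$ lies on $[Q_+\eta,Q_+\xi']$ or on $[Q_+\xi',Q_+\zeta]$. So there is $\eta_+\in\{\eta,\zeta\}$ such that $\theta_+=(\xi,\xi',\eta_+)$ satisfies $\pi_+(\theta_+)=x$. In the same way we get $\theta_-=(\xi,\xi',\eta_-)$ with $\pi_-(\theta_-)=y$, where $\eta_-$ is one of two fixed points different from $\xi$.

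As $\xi'\to\xi$, both $c(\theta_+)$ and $c(\theta_-)$ stay at bounded distance from the projection of $1$ on a geodesic $(\xi,\xi')$, and this projection goes to infinity. Glue the positive half of $\gamma_{\theta_+}$ to the negative half of $\gamma_{\theta_-}$. We get $K'$-sections, with $K'$ independent of $\xi'$, which all have endpoints $(x,y)$ by Lemma \ref{lem_center}. Their points of level $0$ go to infinity, contradicting Lemma \ref{lem_sections}(2).
\end{proof}

\subsection{Cocompactness and contractibility of the core}

\begin{prop}\label{prop_model}
One has $\C=\pi(\Theta)=\Cb\cap(T_+\times T_-)$, and $\pi:\Theta\to\C$ is proper. The core is a model. It is contractible, locally contractible, and has dimension at most $2$.
\end{prop}

\begin{proof}
A triple with a repeated point is sent into $\Lambda$. By Lemma \ref{lem_disjoint}, a triple of $\Theta$ is not. With Proposition \ref{prop_median}, this gives the two equalities, and $\pi^{-1}(\C)=\Theta$. Since $(\partial F)^3$ is compact, $\pi:\Theta\to\C$ is proper. So the action of $F$ on $\C$ is properly discontinuous and cocompact, as it is on $\Theta$.

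Thus $\C$ is the complement in $T_+\times T_-$ of the traces of the light quadrants, and it projects onto both trees. Suppose that two light quadrants $\delta_+\times\delta_-$ and $\delta'_+\times\delta'_-$ face each other. Since $Q_+$ is onto, there is $\xi$ with $Q_+\xi\in\delta_+\cap\delta'_+$. As $Q_-\xi\in\delta_-\cup\delta'_-$, one of the two quadrants contains $Q(\xi)$, which is absurd. By Fact \ref{fact_gui}(1), $\C$ is a retract of $T_+\times T_-$. The remaining statements follow.
\end{proof}

\section{Characterization of the core}\label{sec_char}

\subsection{The smallest pseudo-Anosov model}

\begin{thm}[Characterization of the core]\label{thm_char}
The core is a pseudo-Anosov model, whose shadow map is the inclusion $\C\subset D$. For any pseudo-Anosov model $Z$, there is a unique continuous $G$-map $\C\to Z$, and it is an embedding.
\end{thm}

\begin{proof}
The triple $\gamma_\theta(n)^{-1}\theta=c(\Phi^n\theta)^{-1}\Phi^n\theta$ has $1$ as a center, so it lies in a fixed compact subset of $\Theta$. Taking for $B$ the image of this set, we see that $\gamma_\theta$ is a section of the point $\pi(\theta)$. By Lemma \ref{lem_center}, the shadow map is the inclusion. It is injective, and $\C$ has convex fibers, so $\C$ is pseudo-Anosov.

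Let $Z$ be a pseudo-Anosov model, and $E=\sigma(Z)$. This set is connected. Its fibers are images of leaves, so they are convex. By Fact \ref{fact_gui}(2), the complement of $\overline E=E\cup\Lambda$ is a union of quadrants. These quadrants are light, so $\Cb\subset E\cup\Lambda$, and $\C\subset E$.

Since $\sigma$ is injective, $j=\sigma^{-1}:\C\to Z$ is well defined and equivariant. If $z_k\to z$ in $\C$, then $j(z_k)$ stays in a compact set by Lemma \ref{lem_shadow}, and its only possible accumulation point is $j(z)$. So $j$ is continuous, and it is an embedding because $\sigma\circ j$ is the identity. By Lemma \ref{lem_shadow}, any continuous $G$-map $j'$ also satisfies $\sigma\circ j'=\mathrm{id}$, so $j'=j$.
\end{proof}

In particular, the identity is the only continuous $G$-map $\C\to\C$.

\begin{proof}[Proof of the Main Theorem]
If $F$ is torsion-free, it acts freely on $\C$. The quotient $X=\C/F$ is compact, aspherical, locally contractible and of dimension at most $2$, so it is an ANR. The element $t^{-1}$ induces a pseudo-Anosov homeomorphism $f$ of $X$. A compact ANR of dimension $1$ has no expansive homeomorphism \cite{Ka}, so $\dim X=2$. Theorem \ref{thm_char}, applied to $\tilde X'$, gives the embedding $j$.

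If $(X',f')$ has the same minimality property, there is also an embedding $X'\to X$. Since $F$ has trivial center, its $F$-equivariant lift is a $G$-map. The composition $\C\to\tilde X'\to\C$ is the identity, so both embeddings are homeomorphisms.
\end{proof}

\subsection{Examples}\label{sec_examples}

\paragraph{Example 1: closed surfaces.}
A pseudo-Anosov homeomorphism of a closed hyperbolic surface $\Sigma$ is pseudo-Anosov in our sense. Its leaves are those of the two lifted foliations, a singular leaf being counted with all its prongs. So $X$ embeds in $\Sigma$ by a homotopy equivalence. Such a map is onto, and we recover Thurston's normal form.

\paragraph{Example 2: free groups.}
Suppose that a finite connected $2$-dimensional simplicial complex has an expansive homeomorphism. The points having no neighbourhood homeomorphic to $\R^2$ form an invariant finite graph, which must be a finite set by \cite{Ka}. Then each edge lies in exactly two triangles, so $H_2(\cdot\,;\Z/2)\neq0$. Hence $X$ is never a finite complex when $F$ is free. This is the topological form of the obstruction found in \cite[Section 9]{Gui}.

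\paragraph{Example 3: automorphisms with periodic conjugacy classes.}
Consider any exponentially growing automorphism of a free group. Its mapping torus is hyperbolic relative to the mapping tori of its maximal polynomially growing subgroups \cite{DL}. Kill a deep enough characteristic subgroup of finite index in each of the polynomially growing subgroups. By the Dehn filling theorem \cite{Os}, one gets an automorphism of an infinite hyperbolic group, with hyperbolic mapping torus. Theorem \ref{thm_char} then gives a pseudo-Anosov homeomorphism of a compact orbispace. For a surface, this amounts to replacing punctures by cone points. We do not prove that the result is independent of the filling.

\subsection{Global shadowing}

Here $F$ is torsion-free. Recall that $\Omega\subset X$ is the closure of the set of points recurrent for both $f$ and $f^{-1}$.

\begin{thm}[compare \cite{Ha}]\label{thm_shadow}
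Let $f'$ be any homeomorphism of a compact connected ANR $X'$ inducing $\Phi$. Then there is a compact $f'$-invariant set $\Omega'\subset X'$ and a continuous surjection $\Omega'\to\Omega$ which semi-conjugates $f'$ to $f$. In particular $\htop(f')\geq\htop(f)$.
\end{thm}

\begin{proof}
First note that at least one coordinate of any point $(x,y)=\pi(\xi_1,\xi_2,\xi_3)$ of $\C$ is a cut point. Otherwise, two of the points $Q_+\xi_i$ would be equal to $x$, and two of the points $Q_-\xi_i$ would be equal to $y$. Then $(x,y)=Q(\xi_i)\in\Lambda$ for some $i$, a contradiction.

Let $Z=\tilde X'$. Take $z=(x,y)\in\C$ whose image in $X$ is recurrent in both directions, and assume for instance that $x$ is a cut point. The set $\sigma_+(Z)$ is connected, and dense in $D_+$ by Lemma \ref{lem_shadow}, so $x=\sigma_+(w)$ for some $w\in Z$. The sections of $z$ and $w$ are therefore $A$-close in all levels $n\geq0$, for some $A$.

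By recurrence, there are $g_k\in Ft^{n_k}$ with $n_k\to+\infty$ and $g_k^{-1}z\to z$. The translated sections, which are sections of $g_k^{-1}z$ and $g_k^{-1}w$, are $A$-close in all levels $n\geq -n_k$. Lemma \ref{lem_sections}(3) gives $\sigma(g_k^{-1}w)\to z$. Since $\sigma(Z)\cap\C$ is closed in $\C$, we get that $\sigma(Z)$ contains the preimage $\tilde\Omega\subset\C$ of $\Omega$.

If $\sigma(w')\in\C$, the sections of $w'$ and $\sigma(w')$ are uniformly close by Lemma \ref{lem_sections}(2). So $\sigma$ sends a convergent sequence of $\sigma^{-1}(\tilde\Omega)$ into a compact subset of $\C$, and $\sigma^{-1}(\tilde\Omega)$ is closed in $Z$. We take $\Omega'=\sigma^{-1}(\tilde\Omega)/F$. Finally, $\htop(f)=\htop(f_{|\Omega})$ by Poincar\'e recurrence and the variational principle.
\end{proof}

\section{Symbolic dynamics and entropy}\label{sec_entropy}

From now on, $F$ is free with basis $S$, and $\Phi$ is atoroidal. For $n\in\Z$, let $L_n=\max_{s\in S}|\Phi^n(s)|$, so that $d_n\leq L_{n-j}\,d_j$ for all $n,j$. The growth rates are $\lambda=\lim L_n^{1/n}$ and $\mu=\lim L_{-n}^{1/n}$, as $n\to+\infty$. This section is devoted to the following result.

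\begin{thm}\label{thm_entropy}
The homeomorphism $f$ is a factor of a subshift of finite type, and $\htop(f)=\max(\log\lambda,\log\mu)$.
\end{thm}

By \cite{Fr2}, an expansive factor of a subshift of finite type has Markov partitions and a rational zeta function.

\subsection{A Markov property for triples}

The levels $Y_n$ are now trees, and we take for $c(\theta)$ the exact center of the tripod. Let $\Theta_1=\{\theta\mid c(\theta)=1\}$. This is the compact open set of triples of infinite reduced words with distinct first letters, and it meets each $F$-orbit of $\Theta$ once. So $\Phi$ induces a homeomorphism $\tau(\theta)=c(\Phi\theta)^{-1}\Phi\theta$ of $\Theta_1$.

The point $\gamma_\theta(n)$ is the unique $g\in Ft^n$ such that $g^{-1}\theta\in\Theta_1$. For $\theta\in\Theta_1$, this gives
\begin{equation}\label{eq_steps}
\gamma_\theta(0)=1,\qquad \gamma_\theta(n+1)=\gamma_\theta(n)\;t\;c(\Phi\tau^n\theta).
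\end{equation}
A \emph{$k$-block} is a non-empty subset of $\Theta_1$ obtained by prescribing the three prefixes of length $k$.

\begin{lem}\label{lem_markov}
There are $p\geq1$ and $k_0$ with the following property. Let $k\geq k_0$, and let $(b_n)_{n\in\Z}$ be $k$-blocks such that $\tau^p(b_n)\cap b_{n+1}\neq\emptyset$ for all $n$. Then there is $\theta\in\Theta_1$ such that $\tau^{pn}(\theta)\in b_n$ for all $n$.
\end{lem}

\begin{proof}
By Brinkmann's theorem \cite{Br}, there is $p$ such that $\max(|\Phi^pw|,|\Phi^{-p}w|)\geq2|w|$ for all $w\in F$. Consider the homeomorphisms $\psi=c(\Phi^p\theta)^{-1}\circ\Phi^p$ of $\partial F$, for $\theta\in\Theta_1$. There are finitely many of them. By bounded cancellation \cite{Coo}, there is $A$ such that each $\psi^{\pm1}$ sends the cylinder of any word $w$ into the cylinder of a word of length at least $|\Phi^{\pm p}w|-A$. We take $k_0=A+1$.

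Choose $\theta_n\in b_n$ with $\tau^p\theta_n\in b_{n+1}$, and let $\psi_n$ be the corresponding map. Define $\Psi_n$ by $\Psi_0=\mathrm{id}$ and $\Psi_{n+1}=\psi_n\Psi_n$. Fix $i\in\{1,2,3\}$. Let $w_n$ be the $i$-th prefix of $b_n$, let $U_n\subset\partial F$ be its cylinder, and let $V_n=\Psi_n^{-1}(U_n)$. By the choice of $\theta_n$, the set $\psi_n(U_n)$ meets $U_{n+1}$, so $V_n$ meets $V_{n+1}$.

If $|\Phi^pw_n|\geq2k$, then $\psi_n(U_n)$ lies in the cylinder of a word longer than $k$. This cylinder meets $U_{n+1}$, so it is strictly contained in it, and $V_n\subsetneq V_{n+1}$. Similarly, if $|\Phi^{-p}w_n|\geq 2k$, then $V_n\subsetneq V_{n-1}$. Thus each $V_n$ is strictly contained in one of its two neighbours. In particular, $V_n\subsetneq V_{n+1}$ implies $V_{n+1}\subsetneq V_{n+2}$. So either the sequence is monotone, or for some $n$,
$$\dots\supset V_{n-2}\supset V_{n-1}\qquad\text{and}\qquad V_n\subset V_{n+1}\subset\cdots.$$
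In both cases the compact sets $V_n$ have a common point $\xi_i$.

Let $\theta=(\xi_1,\xi_2,\xi_3)$. Then $\Psi_n\theta\in b_n\subset\Theta_1$. As $\Psi_n\theta$ is in the $F$-orbit of $\Phi^{pn}\theta$, it is equal to $\tau^{pn}\theta$.
\end{proof}

\begin{cor}\label{cor_graph}
There is a finite oriented graph $\Gamma$, with vertices labelled by elements of $Ft$, with the following property. The sections $\gamma_\theta$, $\theta\in\Theta_1$, are exactly the sequences defined by $\gamma(0)=1$ and $\gamma(n+1)=\gamma(n)a_n$, where $(a_n)$ is the sequence of labels of a bi-infinite path of $\Gamma$.
\end{cor}

\begin{proof}
Choose $k$ such that $c(\Phi\theta)$ is constant on each $k$-block. Choose $k'\geq\max(k,k_0)$ such that $\tau^i$ sends each $k'$-block into a $k$-block for $0\leq i<p$. For $\ell\geq k'$, let $\Gamma$ be the graph whose vertices are the $\ell$-blocks, with an edge from $b$ to $b'$ when $\tau(b)$ meets $b'$. Label $b$ by $t\,c(\Phi\theta)$, for $\theta\in b$. By uniform continuity, we can choose $\ell$ so that for any path $b_0,\dots,b_p$ and any $i\leq p$, the sets $\tau^i(b_0)$ and $b_i$ lie in the same $k'$-block.

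Each $\tau$-orbit defines a path of $\Gamma$. Conversely, given a path $(b_n)$, apply Lemma \ref{lem_markov} to the $k'$-blocks containing the sets $b_{pn}$. We get $\theta$ such that $\tau^n\theta$ and $b_n$ lie in the same $k$-block for all $n$. We conclude by (\ref{eq_steps}).
\end{proof}

\subsection{Counting centers}

For $n\geq 0$, let $N_n$ be the number of $F$-orbits of pairs $(c_0(\theta),c_n(\theta))$, $\theta\in\Theta$.

\begin{lem}[compare \cite{BBC}]\label{lem_count}
There is $C$ such that $N_n\leq C\sum_{j=0}^nL_{n-j}L_{-j}$. In particular, $\limsup\frac1n\log N_n\leq\max(\log\lambda,\log\mu)$.
\end{lem}

\begin{proof}
We view all the trees $Y_j$ as having vertex set $F$. We have to count the values of $c_0(\theta)$ when $c_n(\theta)=1$. For $0\leq j\leq n$, let $P_j$ be the set of edges of $Y_j$ such that the $Y_n$-geodesic between their endpoints contains the vertex $1$. This geodesic has length at most $L_{n-j}$, and $Y_j$ has $\#S$ orbits of edges, so $\#P_j\leq 2L_{n-j}\,\#S$.

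Let $W$ be the subtree of $Y_0$ spanned by the endpoints of all the edges in $P_0,\dots,P_n$. An edge of $P_n$ joins $1$ to a point at $d_0$-distance at most $L_{-n}$. If $j<n$, the $Y_{j+1}$-geodesic between the endpoints of an edge of $P_j$ has length at most $L_1$, and it contains an edge of $P_{j+1}$. So each endpoint of an edge of $P_j$ is at $d_0$-distance at most $L_1L_{-1}L_{-j}$ from an endpoint of an edge of $P_{j+1}$. Building $W$ from $j=n$ down to $j=0$, we find that it has at most $C\sum_j L_{n-j}L_{-j}$ vertices.

Now let $c_n(\theta)=1$. The vertex $1$ separates any two points of $\theta$ in $Y_n$, so each side of $\theta$ in $Y_0$ contains an edge of $P_0$. These three edges cannot all lie in the same leg of the tripod. Hence $c_0(\theta)\in W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_entropy}]
Send a bi-infinite path of $\Gamma$ to the image in $X$ of $e(\gamma)$, where $\gamma$ is the section of Corollary \ref{cor_graph}. This map is onto, continuous by Lemma \ref{lem_sections}(3), and semi-conjugates the shift to $f$.

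Fix a metric on $X$ and $\varepsilon>0$. There is $k$ such that any two triples with $d_j(c_j\theta,c_j\theta')\leq R$ for $|j|\leq k$ have $\varepsilon$-close images in $X$. Otherwise, we could normalize $\theta\in\Theta_1$ and pass to a limit, using that each $c_j$ is locally constant; this would give two triples with distinct images whose sections stay $R$-close. Now assume that $\theta$ and $\theta'$ have the same centers $c_0$ and $c_n$. By Lemma \ref{lem_sections}(2), the $f$-orbits of their images are $\varepsilon$-close between times $k$ and $n-k$. So $X$ has an $(n-2k,\varepsilon)$-spanning set of cardinality at most $N_n$, and Lemma \ref{lem_count} gives the upper bound on the entropy.

For the lower bound we repeat Bowen's argument \cite{Bw}. Let $h>\htop(f)$. Two close points of $\C$, whose projections stay very close up to time $n$, themselves stay close up to time $n$. So a compact path $J\subset\C$ is covered by $O(e^{nh})$ sets having small images under $\tilde f^n$, and $\tilde f^n(J)$ meets $O(e^{nh})$ $F$-translates of $B$. Since it is connected, if it joins $gB$ to $g'B$, then $d(g,g')=O(e^{nh})$.

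Fix $z\in\C$, and choose $g_n$ with $\tilde f^n(z)\in g_nB$. A path from $z$ to $\tilde f(z)$ gives $d(g_n,g_{n+1})=O(e^{nh})$, so $|g_n|=O(e^{nh})$. For $s\in S$, a path from $z$ to $sz$ gives $d(g_n,\Phi^n(s)g_n)=O(e^{nh})$. Thus $L_n=O(e^{nh})$, and $\log\lambda\leq\htop(f)$. The same argument for $f^{-1}$ gives $\log\mu\leq\htop(f)$.
\end{proof}

\section{Application to fibered cones}\label{sec_cone}

Let $G$ be as in the previous section. The kernel $F_u$ of a fibration $u:G\to\Z$ is finitely presented by \cite{FH}. It is then free, being a finitely presented normal subgroup of infinite index in a group of cohomological dimension $2$ \cite{Bi}. So $u$ has a core $\C_u$, which is a $G$-space. Its suspension flow is the translation along $\R$ on
$$M_u=(\C_u\times\R)/G,\qquad g.(z,r)=(gz,r+u(g)).$$
The closed orbits of this flow are described by the set $\PP_u$ of elements $g\in G$ which fix a point of $\C_u$ and satisfy $u(g)>0$. Define
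$$\A_u=\{v\in H^1(G;\R)\mid v(g)>0\text{ for all }g\in\PP_u\}.$$

\begin{thm}[compare \cite{Fr1}]\label{thm_cone}
Let $u$ be a fibration of $G$.
\begin{enumerate}
\item The set $\A_u$ is an open cone containing $u$, defined by finitely many integral inequalities.
\item Any primitive integral class $v\in\A_u$ is a fibration. The cores $\C_u$ and $\C_v$ are $G$-equivariantly homeomorphic, $\A_v=\A_u$, and the flows on $M_u$ and $M_v$ are orbit equivalent.
\item No fibration lies in the boundary of $\A_u$.
\end{enumerate}
\end{thm}

\begin{proof}
We use the notations of section \ref{sec_entropy} for $u$.

\emph{Step 1: the cone.} Let $\A'$ be the set of classes $v$ which are positive on the product of the labels of every simple oriented cycle of $\Gamma$. A finite path of $\Gamma$ decomposes into simple cycles and a path of bounded length. So for $v\in\A'$, there are $a,b>0$ such that
\begin{equation}\label{eq_slope}
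v(\gamma_\theta(n))-v(\gamma_\theta(i))\geq a(n-i)-b\qquad\text{for all $\theta\in\Theta$ and $i\leq n$.}
\end{equation}
Suppose that $g$ fixes $\pi(\theta)$, with $u(g)=q>0$. Then $g^j\gamma_\theta(0)=\gamma_{g^j\theta}(jq)$ is $R$-close to $\gamma_\theta(jq)$ by Lemma \ref{lem_sections}(2), so $v(g)\geq aq>0$. Thus $\A'\subset\A_u$. Conversely, let $g$ be the product of the labels of a cycle. Repeating this cycle gives a section $\gamma_\theta$ which is translated by $g$, so $g$ fixes $\pi(\theta)$ and $g\in\PP_u$. Hence $\A_u=\A'$, which proves the first assertion.

\emph{Step 2: $\C_u$ is a pseudo-Anosov model for $v$.} Let $v\in\A_u$ be primitive and integral, and let $F_v=\ker v$. Recall that $\theta\in g\Theta_1$ if and only if $g$ lies on $\gamma_\theta$. By (\ref{eq_slope}), each $\gamma_\theta$ meets a fixed set of the form $\{|v|\leq b'\}$. This set is a finite union of cosets $F_vg_i$, so the action of $F_v$ on $\Theta$ is cocompact.

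If $g\Theta_1$ meets $\Theta_1$, then $g=\gamma_\theta(n)$ for some $\theta\in\Theta_1$. By (\ref{eq_slope}), a bound on $|v(g)|$ gives a bound on $|n|$, which leaves finitely many possibilities for $g$. Any compact subset of $\Theta$ lies in finitely many translates of $\Theta_1$, so the action of $F_v$ on $\Theta$ is properly discontinuous.

Since $\pi$ is proper, $F_v$ acts properly discontinuously and cocompactly on the connected space $\C_u$. So $F_v$ is finitely generated, $v$ is a fibration, and $\C_u$ is a model for $v$.

A section of $\pi(\theta)$ in this model consists of points $g_n\in v^{-1}(n)$ such that $g_n^{-1}\theta$ stays in a compact set. These points are at bounded distance from $\gamma_\theta$ in $G$. By (\ref{eq_slope}), each half of this section is at finite Hausdorff distance from the corresponding half of $\gamma_\theta$. By Lemma \ref{lem_sections}(1), the stable and unstable leaves for $v$ are therefore those for $u$, and the model is pseudo-Anosov.

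\emph{Step 3: the cores coincide.} Theorem \ref{thm_char} gives a $G$-embedding $\C_v\to\C_u$. So any $g\in\PP_v$ fixes a point of $\C_u$. One has $u(g)\neq0$ because $F_u$ acts freely, and $u(g)<0$ would give $g^{-1}\in\PP_u$, hence $v(g)<0$. Therefore $\PP_v\subset\PP_u$, and $u\in\A_v$. We can now exchange $u$ and $v$, and we get $\PP_u=\PP_v$ and a $G$-embedding $\C_u\to\C_v$. By uniqueness in Theorem \ref{thm_char}, the two embeddings are inverse to each other.

\emph{Step 4: the flows.} Using a partition of unity, choose a continuous function $\beta:\C_u\times\R\to\R$ such that $\beta(gz,r+u(g))=\beta(z,r)+v(g)$. The difference $\beta(\pi(\theta),n)-v(\gamma_\theta(n))$ is uniformly bounded. By (\ref{eq_slope}), there is $r_0>0$ such that $\beta(z,r+r_0)>\beta(z,r)+1$ for all $(z,r)$. After averaging $\beta(z,\cdot)$ over $[r,r+r_0]$, we can assume that it is an increasing homeomorphism of $\R$. Then $(z,r)\mapsto(z,\beta(z,r))$ induces a homeomorphism $M_u\to M_v$ which sends oriented orbits to oriented orbits. This proves the second assertion.

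If two cones $\A_u$ and $\A_v$ meet, they share a primitive integral class, so they are equal. If a fibration $v$ were in $\partial\A_u$, the open cone $\A_v$ would meet $\A_u$. Then $v\in\A_v=\A_u$, a contradiction.
\end{proof}

\begin{cor}
If $u$ and $v$ are fibrations in the same cone, then $\partial F_u$ and $\partial F_v$ are $G$-equivariantly homeomorphic.
\end{cor}

\begin{proof}
Both are the space of ends of $\C_u$.
\end{proof}

\section{The fully irreducible case}\label{sec_iwip}

Assume that $\Phi$ is atoroidal and \emph{fully irreducible}, i.e.\ no non-trivial proper free factor is periodic up to conjugacy. Let $T_1,T_2$ be the metric completions of its stable and unstable trees \cite{GJLL}. The group $F$ acts on them isometrically, irreducibly, and with dense orbits. These actions extend to $G$, with $t^{-1}$ acting as a homothety of ratio $\lambda>1$ on $T_1$ and $1/\mu<1$ on $T_2$. Let $o=(o_1,o_2)$ be the fixed point of $t$.

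By \cite[Prop.~3.1, Cor.~5.2, Prop.~4.19]{Gui}, there is a smallest non-empty closed connected $F$-invariant subset $\C(T_1\times T_2)$ with convex fibers, and it is CAT(0) for its path metric. Its geodesics are monotone in each coordinate, so this metric is bi-Lipschitz to the one induced from $T_1\times T_2$.

\begin{thm}\label{thm_iwip}
The core $\C$ is $G$-equivariantly homeomorphic to $\C(T_1\times T_2)$. In particular, $\C(T_1\times T_2)/F=X$ is compact and locally CAT(0), and $f$ multiplies the two transverse metrics by $\lambda$ and $1/\mu$. Moreover,
$$\dim_H X=1+\max\Big(\frac{\log\lambda}{\log\mu},\frac{\log\mu}{\log\lambda}\Big).$$
\end{thm}

\begin{proof}
\emph{Step 1: identification of the two cores.} For $g,h\in F$ and $n\in\Z$, one has
\begin{equation}\label{eq_scale}
d(go_1,ho_1)\leq C\lambda^{-n}d_n(g,h),\qquad d(go_2,ho_2)\leq C\mu^{n}d_n(g,h).
\end{equation}
So for $z\in\C$ the limits
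$$\rho_1(z)=\lim_{n\to+\infty}s_n(z)o_1,\qquad \rho_2(z)=\lim_{n\to-\infty}s_n(z)o_2$$
exist, with errors $O(\lambda^{-n})$ and $O(\mu^n)$, and do not depend on the choice of the section. The map $\rho=(\rho_1,\rho_2)$ is $G$-equivariant, and continuous as in Lemma \ref{lem_shadow}. The point $\rho(z)$ is at bounded distance from $s_0(z)o$.

By \cite[Cor.~1.5]{KL}, the sum of the translation lengths in $T_1$ and $T_2$ is bi-Lipschitz equivalent to the cyclically reduced length. Any word can be made cyclically reduced by adding at most one letter, so $g\mapsto go$ is a quasi-isometric embedding of $F$ into $T_1\times T_2$. Hence $\rho$ is proper. Moreover, $z$ and $w$ are in the same stable leaf if and only if
$$\lambda^nd(\rho_1z,\rho_1w)+\mu^{-n}d(\rho_2z,\rho_2w)$$
is bounded for $n\geq0$, that is, if and only if $\rho_1(z)=\rho_1(w)$. Similarly, the unstable leaves are the fibers of $\rho_2$. So $\rho$ is an embedding, and its image is closed, connected, and has convex fibers. Therefore $\C(T_1\times T_2)\subset\rho(\C)$.

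By its characterization, $\C(T_1\times T_2)$ is $G$-invariant. Its preimage under $\rho$ is a closed connected $G$-invariant subset of $\C$ which meets each leaf in a connected set, so it is a pseudo-Anosov model. Theorem \ref{thm_char} gives a continuous $G$-map from $\C$ into this subset. This map is the identity, so $\C(T_1\times T_2)=\rho(\C)$.

\emph{Step 2: the dimension.} Let $h=\max(\log\lambda,\log\mu)$ and $\alpha=\frac1{\log\lambda}+\frac1{\log\mu}$. We have to prove that $\dim_HX=h\alpha$. Given a small $r>0$, let $n,k$ be the integer parts of $|\log r|/\log\lambda$ and $|\log r|/\log\mu$, so that $n+k=\alpha|\log r|+O(1)$.

Partition $\Theta_1$ according to the pair $(c_{-k}(\theta),c_n(\theta))$. By (\ref{eq_scale}), each piece has an image of diameter $O(r)$. These pairs fall into at most $N_{n+k}$ orbits under $F$. Each orbit contains boundedly many of them, since a pair determines $c_0(\theta)$ up to distance $R$ by Lemma \ref{lem_sections}(2). So $X$ is covered by $O(N_{n+k})$ sets of diameter $O(r)$, and Lemma \ref{lem_count} gives $\dim_HX\leq h\alpha$.

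Since $f$ is expansive, it has an ergodic probability measure $\nu$ of maximal entropy, and this entropy is $h$ by Theorem \ref{thm_entropy}. Let $V(x,\varepsilon,k,n)$ be the set of points whose orbit stays $\varepsilon$-close to that of $x$ between times $-k$ and $n$. The Brin--Katok formula \cite{BK}, in the two-sided form used in \cite{Yo}, says that for $\nu$-almost every $x$,
$$\lim_{\varepsilon\to0}\ \liminf_{k,n\to\infty}\ \frac{-\log\nu(V(x,\varepsilon,k,n))}{n+k}=h.$$
The map $f$ is $\lambda$-Lipschitz and $f^{-1}$ is $\mu$-Lipschitz, so the ball of radius $\varepsilon r$ about $x$ is contained in $V(x,\varepsilon,k,n)$. Thus the lower pointwise dimension of $\nu$ is at least $h\alpha$ almost everywhere. The mass distribution principle gives $\dim_HX\geq h\alpha$.
\end{proof}

In particular, $\Phi$ and $\Phi^{-1}$ have the same growth rate if and only if the Hausdorff dimension of $X$ is equal to its topological dimension.

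\end{document}
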